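\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\newcommand{\del}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar{\partial}}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\N}{\nabla}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bint}{\int_{\partial D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Nonpositive holomorphic sectional curvature]{Complex manifolds with nonpositive holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that a compact Hermitian manifold with nonpositive holomorphic sectional curvature either has ample canonical bundle, or contains a flat complex line along which the Ricci curvature has mean zero. No K\"ahler, pluriclosed or hyperbolicity assumption is made. This follows from a criterion valid on every compact complex manifold: the canonical bundle is ample if and only if it has positive degree on every Ahlfors current. The proofs use a variational problem for holomorphic discs.
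\end{abstract}


\maketitle

\section{Introduction}

By work of Wu-Yau \cite{WuYau}, Tosatti-Yang \cite{TosattiYang} and Diverio-Trapani \cite{DiverioTrapani}, a compact K\"ahler manifold with quasi-negative holomorphic sectional curvature has ample canonical bundle. Yang and Zheng \cite{YangZheng} extended this to Hermitian metrics of quasi-negative real bisectional curvature, still assuming that the manifold is K\"ahler. On K\"ahler manifolds, Tang \cite{Tang} and Wan \cite{Wan} have recently obtained nefness and ampleness from a Hermitian metric with nonpositive, respectively quasi-negative, holomorphic sectional curvature. Without a K\"ahler assumption, Lee and Streets \cite{LeeStreets} used pluriclosed flow to prove a dichotomy for metrics with nonpositive curvature operator. Either the manifold carries a nonzero $dd^c$-exact positive current, or the canonical bundle is nonnegative on curves, and is ample if the curvature is negative.

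The strictly negative case has since been settled by a different method. OpenAI \cite{OpenAI} (cf.\ \cite{Iwai}) used extremal holomorphic discs to show that a compact K\"ahler manifold with no entire curves has ample canonical bundle. Qin-Tian \cite{QinTian} and Li-Sun-Wang-Zhou \cite{LSWZ} then removed the K\"ahler hypothesis. These ampleness theorems do not apply once the manifold contains an entire curve, which nonpositive curvature allows.

Our main result identifies the exact obstruction to ampleness in nonpositive curvature. Let $(M^{2n}, J, h)$ be a compact connected Hermitian manifold, with Chern curvature $\Omega^h$ and Chern-Ricci form $\rho_C(h) = -\ddb \log\det h$. The holomorphic sectional curvature is $H(v) = \Omega^h(v,\bar v,v,\bar v)/\brs{v}^4$. Following \cite{LeeStreets}, $h$ has nonpositive curvature operator if
\begin{align} \label{f:curvop}
\xi^{\bar j i} \xi^{\bar l k} \Omega^h_{i \bar j k \bar l} \leq 0
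\end{align}
for all Hermitian tensors $\xi$. Taking $\xi$ of rank one shows that this implies $H \leq 0$. By a \emph{flat line} we mean a holomorphic map $f : \C \to M$ with $\brs{f'} \equiv 1$. When $H \leq 0$, a flat line is totally geodesic for the Chern connection and satisfies $H(f') \equiv 0$, by (\ref{f:bochner}) below.

\begin{thm} \label{t:mainthm} Let $(M^{2n}, J, h)$ be a compact Hermitian manifold with nonpositive holomorphic sectional curvature. Then exactly one of the following holds:
\begin{enumerate}
\item There is a flat line $f : \C \to M$ such that
\begin{align*}
\lim_{r \to \infty} \frac{1}{r^2} \int_{\brs{z} < r} f^* \rho_C(h) = 0.
\end{align*}
\item $(M^{2n}, J)$ is projective, with ample canonical bundle $K_M$.
\end{enumerate}
If $h$ has nonpositive curvature operator, then in both cases $K_M \cdot C \geq 0$ for every curve $C$.
\end{thm}

\noindent Case (1) occurs for tori, and for non-K\"ahler manifolds such as the Iwasawa manifold. Flat lines can also occur in case (2). An example is the theta divisor of a nonhyperelliptic genus three curve which double covers an elliptic curve, with the metric induced from the Jacobian. For the curvature operator, Theorem \ref{t:mainthm} shows that the second alternative of \cite{LeeStreets} always holds.

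We derive Theorem \ref{t:mainthm} from a criterion that involves no curvature condition. An \emph{Ahlfors current} is a limit $S$ of the currents of integration over holomorphic discs $f_k$, divided by their areas, where the ratio of boundary length to area tends to zero. It is a nonzero closed positive current, so it has a degree $K_M \cdot S$.

\begin{thm} \label{t:criterion} Let $(M^{2n}, J)$ be a compact complex manifold. Then $K_M$ is ample if and only if $K_M \cdot S > 0$ for every Ahlfors current $S$.
\end{thm}

\noindent By a theorem of Duval \cite{Duval}, $M$ has no entire curves precisely when it has no Ahlfors currents. Thus the ampleness theorem of \cite{OpenAI, QinTian, LSWZ} is the case of Theorem \ref{t:criterion} in which the condition is vacuous. We also note the following consequences.

\begin{cor} \label{c:ample} A compact Hermitian manifold $(M^{2n}, J, h)$ is projective with ample canonical bundle under any one of the following conditions:
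\begin{enumerate}
\item $H \leq 0$, and $\rho_C(h)$ is nonzero in every direction in which $H$ vanishes.
\item There are constants $a, b \geq 0$ so that the mixed curvature $a \rho_C(h) + b H$ is negative on all unit vectors.
\item The class $c_1(K_M)$ contains a symplectic form taming $J$. This holds for instance if the $(1,1)$ part of the Bismut-Ricci form is negative.
\end{enumerate}
\end{cor}

\noindent Item (2) extends the ampleness theorem of Chu-Lee-Tam \cite{ChuLeeTam} from K\"ahler to Hermitian metrics. Item (3) answers, for the canonical class, the question of Streets and Tian \cite{PCF} whether a taming symplectic form forces a complex manifold to be K\"ahler.

We do not prove the conjecture (\cite{YangZheng} Conjecture 1.1) that quasi-negative $H$ implies ampleness on every compact complex manifold. Theorem \ref{t:mainthm} reduces it to excluding the lines in case (1). Nor do we prove that $K_M$ is nef in case (1), and in particular the inequality $K_M \cdot C \geq 0$, which \cite{LeeStreets} also obtain for nonpositive real bisectional curvature on pluriclosed manifolds, is shown here only under (\ref{f:curvop}). Theorem \ref{t:criterion} has no direct analogue for nefness: on the standard Hopf surface every closed current has degree zero, but $K_M$ is not nef.

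The scheme of the proof of Theorem \ref{t:criterion} comes from \cite{OpenAI}. One maximizes a functional of discs which rewards the derivative at the center, takes second variations along a frame which is orthonormal on the boundary, and deduces nefness and a volume bound. We use Forstneri\v{c}'s theorem \cite{Forstneric} to deform discs as in \cite{LSWZ}, and Morse inequalities to pass from the volume bound to bigness as in \cite{QinTian}.

In the earlier ampleness proofs, hyperbolicity bounds the derivatives of all discs. Here there is no such bound, and the area cannot be used as a penalty because its second variation is uncontrolled on a general Hermitian manifold. We penalize instead by the integral of the closed form $-\rho_C(h)$ together with a boundary energy. The main new estimate is Lemma \ref{l:sections}, which produces variations with controlled boundary derivatives along an arbitrary disc. The derivative of a maximizer at the center is then bounded by comparing it with its reparametrizations.

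\section{Proofs of Theorems}

\subsection{Reduction to an isoperimetric inequality}

Let $\omega$ be the fundamental form of $h$, let $\N$ be its Chern connection, and set $\theta = -\rho_C(h)$, which represents $2\pi c_1(K_M)$. For $\alpha = \sqrt{-1} \alpha_{i \bar j} dz^i \wedge d\bar z^j$ we write $\alpha(v) = \alpha_{i \bar j} v^i \bar v^j$. Unless indicated otherwise, norms are taken with respect to $h$, and positive constants $c, C$ depend only on $(M, J, h)$. Let $D$ be the unit disc, $d\lambda = \pi^{-1} dx\,dy$, and let $d\sigma$ be normalized arclength on $\del D$.

A \emph{smooth disc} is a holomorphic map from a neighborhood of $\bar D$ to $M$. Let $\DD$ be the set of continuous maps $f : \bar D \to M$ which are holomorphic in $D$ and have boundary values in $W^{1,2}$. By (\cite{Forstneric} Theorem 1.2), the graph of a continuous map $\bar D \to M$ which is holomorphic in $D$ has a neighborhood in $\C \times M$ that is fiberwise biholomorphic to an open set in a holomorphic vector bundle over a neighborhood of $\bar D$. This bundle is trivial, so each $f \in \DD$ can be written as
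\begin{align} \label{f:chart}
f(z) = \Psi(z, u(z)).
\end{align}
Here $u : \bar D \to \C^n$ is continuous and holomorphic in $D$, the map $\Psi$ is holomorphic near the graph of $u$, and $\Psi(z, \cdot)$ is locally biholomorphic. The boundary values of $u$ are in $W^{1,2}$, so $u'$ lies in the Hardy space $\mathcal H^2$. For a real $(1,1)$-form $\alpha$ we define
\begin{align*}
A_{\alpha}(f) =&\ \int_D \alpha(f')\, d\lambda, & T_{\alpha}(f) =&\ \int_D \log \brs{z}^{-2} \alpha(f')\, d\lambda,\\
L(f) =&\ \bint \brs{f'} d\sigma, & E(f) =&\ \bint \brs{f'}^2 d\sigma,
\end{align*}
and set $A = A_{\omega}$, $T = T_{\omega}$. Note that $L \leq \sqrt{E}$. By (\ref{f:chart}), all of these quantities are limits of their values on the smooth discs $f_r(z) = f(rz)$ as $r \uparrow 1$. We normalize Ahlfors currents by $S(\alpha) = \lim A_{\alpha}(f_k)/A(f_k)$, where the $f_k$ are smooth discs with $L(f_k)/A(f_k) \to 0$.

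\begin{lemma} \label{l:iso} If $K_M \cdot S > 0$ for every Ahlfors current $S$, then there are $c_0, C_0 > 0$ so that
\begin{align} \label{f:iso}
A_{\theta}(f) \geq 2 c_0 A(f) - C_0 L(f) \qquad \text{for all } f \in \DD.
\end{align}
\begin{proof} Otherwise there are smooth discs with $A_{\theta}(f_k) < k^{-1} A(f_k) - k L(f_k)$. Since $A_{\theta} \geq -CA$, we have $L(f_k)/A(f_k) \to 0$. A subsequence defines an Ahlfors current with $S(\theta) \leq 0$.
\end{proof}
\end{lemma}

We will use two classical facts about a holomorphic map $f$ from a bounded plane domain $G$ to $M$, of area $a$. First, by the Cauchy-Schwarz inequality, given $p \in \C$ and $0 < r_1 < r_2$ there is $s \in (r_1, r_2)$ so that the length of $f$ on $G \cap \del B(p,s)$ is at most $C (a/\log(r_2/r_1))^{1/2}$. Second, if $a$ is small and $f$ is continuous on $\bar G$, then $f(G)$ lies within distance $C \sqrt{a}$ of $f(\del G)$. This is Lelong's lower bound for the area of an analytic curve through the center of a ball.

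Fix $\delta > 0$ so that every closed ball of radius $\delta$ in $M$ lies in one of finitely many relatively compact coordinate balls. Taking $\delta$ small and cutting off multiples of the coordinate functions $\brs{y - x}^2$, we obtain for each $x \in M$ a smooth function $\chi_x$ with
\begin{align} \label{f:chi}
0 \leq \chi_x \leq C d(x, \cdot)^2, \qquad \ddb \chi_x \geq -C\omega, \qquad \ddb \chi_x \geq \omega \ \text{ where } d(x, \cdot) \leq \delta.
\end{align}

\begin{lemma} \label{l:osc} There is $\ve > 0$ with the following property. Given $f \in \DD$, let $m_f$ be the measure $\brs{f'}^2 d\lambda + \brs{f'} d\sigma$ on $\bar D$. If $p \in \bar D$ and $m_f(B(p,r)) \leq \ve$, then $f(\bar D \cap B(p, r/2))$ has diameter at most $\delta$.
\begin{proof} By the first fact there is $s \in (r/2, r)$ so that $f$ maps the boundary of $D \cap B(p,s)$ to a closed curve of length at most $C\sqrt{\ve}$. Now apply the second fact.
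\end{proof}
\end{lemma}

\begin{lemma} \label{l:coercive} Assume (\ref{f:iso}). Then every $f \in \DD$ satisfies
\begin{align} \label{f:coercive}
T_{\theta}(f) \geq c_0 T(f) - C \log(2 + A(f)).
\end{align}
Moreover, for each $\Lambda$ there is $R_0$ so that if $T_{\theta}(f_r) \leq \Lambda$ for all $r \leq \frac{1}{2}$, then $\brs{f'(0)} \leq R_0$.
\begin{proof} For $s \leq 0$ set $a(s) = A(f_{e^s})$ and $\tau(s) = T(f_{e^s})$. For $s < 0$ one has
\begin{align*}
\tau' = 2a, \qquad a' = 2 E(f_{e^s}), \qquad \tfrac{d}{ds} T_{\theta}(f_{e^s}) = 2 A_{\theta}(f_{e^s}).
\end{align*}
Let $s_0$ be the largest $s \leq 0$ with $a(s) \leq \ve$. Lemma \ref{l:osc} and the Cauchy estimates give $\brs{f'} \leq C e^{-s_0}$ on $B(0, e^{s_0}/4)$. Hence $\tau(s_0) \leq C$, and $\brs{T_{\theta}(f_{e^s})} \leq C$ for $s \leq s_0$. For $s > s_0$, (\ref{f:iso}) gives
\begin{align*}
A_{\theta}(f_{e^s}) \geq 2 c_0 a - C_0 \sqrt{a'} \geq c_0 a - C a'/a.
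\end{align*}
Integrating from $s_0$ yields (\ref{f:coercive}).

For the second claim we apply (\ref{f:coercive}) to $f_{e^s}$ with $s_0 < s \leq -\log 2$, obtaining
\begin{align*}
\tau' \geq \max \left\{ 2\ve,\ 2 e^{(c_0 \tau - \Lambda)/C} - 4 \right\}.
\end{align*}
The reciprocal of the right side is integrable over $\tau \in [0,\infty)$. Thus $-s_0$ is bounded in terms of $\Lambda$, and so is $\brs{f'(0)} \leq C e^{-s_0}$.
\end{proof}
\end{lemma}

\begin{lemma} \label{l:compact} Assume (\ref{f:iso}). Let $f_k$ be smooth discs on which $A$, $T$ and $E$ are bounded. After passing to a subsequence, there is $f \in \DD$ so that $f_k \to f$ uniformly on $\del D$ and near $0$, and
\begin{align*}
A_{\theta}(f) \leq \liminf A_{\theta}(f_k), \qquad T_{\theta}(f) \leq \liminf T_{\theta}(f_k), \qquad E(f) \leq \liminf E(f_k).
\end{align*}
\begin{proof} The length of $f_k$ on a boundary arc of length $r$ is $O(\sqrt{r})$, uniformly in $k$. We may assume that the boundary values converge uniformly and weakly in $W^{1,2}$, and that $\brs{f_k'}^2 d\lambda$ and $\theta(f_k') d\lambda$ converge weakly to measures $\mu$ and $\mu_{\theta}$ on $\bar D$. Let $\Sigma$ be the finite set of points with $\mu(\{p\}) \geq \ve/2$. Since $T(f_k)$ is bounded, $0 \notin \Sigma$.

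Let $p \in \bar D \setminus \Sigma$. By Lemma \ref{l:osc}, for large $k$ the map $f_k$ sends a fixed neighborhood of $p$ into a coordinate ball. Apply the Cauchy-Pompeiu formula on $D$ to $\psi f_k$, where $\psi$ is a cutoff function equal to $1$ near $p$. The area term is holomorphic and bounded in a full neighborhood of $p$. The boundary term has derivative bounded in $\mathcal H^2$, hence in $L^4(D)$. So $f_k'$ is bounded in $L^4$ near $p$. It follows that a subsequence converges locally uniformly on $\bar D \setminus \Sigma$ to a map $f$ of finite area, holomorphic in $D \setminus \Sigma$, and that $\mu_{\theta} = \theta(f') d\lambda$ away from $\Sigma$.

Now let $p \in \Sigma$. Choose radii $s_j \downarrow 0$ so that the length of $f$ on $D \cap \del B(p, s_j)$ tends to zero. For $l > j$, the restriction of $f$ to $D \cap \{s_l < \brs{z - p} < s_j\}$ has small area, and its boundary values form at most two short curves. Its image is connected, so by the second fact above its diameter tends to zero as $j \to \infty$, uniformly in $l$. Thus $f$ extends continuously to $p$, and $f \in \DD$.

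Finally, for small $r$ choose $r_k \in (r^2, r)$ so that $f_k$ has length $O(\brs{\log r}^{-1/2})$ on the boundary of the convex domain $G_k = D \cap B(p, r_k)$. Applying (\ref{f:iso}) to $f_k$ composed with a Riemann map of $G_k$, we see that $\int_{G_k} \theta(f_k') d\lambda \geq -O(\brs{\log r}^{-1/2})$. The $\mu$-measure of $\{r^2 \leq \brs{z - p} \leq r\}$ tends to zero with $r$, so $\mu_{\theta}(\{p\}) \geq 0$. Hence $\mu_{\theta} \geq \theta(f') d\lambda$, which gives the first two inequalities. The third is weak lower semicontinuity.
\end{proof}
\end{lemma}

\subsection{Variations of discs}

The results of this subsection do not assume (\ref{f:iso}). In the notation of (\ref{f:chart}), call a section $V = \del_u \Psi(z, u) v$ of $f^* T^{1,0} M$ \emph{admissible} if $v$ is holomorphic in $D$ and continuous on $\bar D$, with $v' \in \mathcal H^2$ and $v(0) = 0$. For small $t \in \C$ it determines discs
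\begin{align*}
f^t(z) = \Psi(z, u(z) + t v(z))
\end{align*}
in $\DD$, with $f^t(0) = f(0)$ and $(f^t)'(0) = f'(0) + t \N_z V(0)$. For a Hermitian metric $g$ we write
\begin{align*}
\varphi_g = \log \frac{\det g}{\det h}, \qquad \Theta_g(f) = T_{\theta}(f) + \bint \varphi_g(f)\, d\sigma.
\end{align*}

\begin{lemma} \label{l:variation} Let $V$ be admissible, and write $\Delta = \del_t \del_{\bar t}|_{t=0}$. Then
\begin{align*}
\Delta \Theta_g(f^t) =&\ - \bint \rho_C(g)(V)\, d\sigma,\\
\Delta A_{\theta}(f^t) \leq&\ C \bint \left( \brs{V} \brs{\N_z V} + \brs{f'} \brs{V}^2 \right) d\sigma,\\
\Delta E(f^t) \leq&\ C \bint \left( \brs{\N_z V}^2 + \brs{f'}^2 \brs{V}^2 \right) d\sigma.
\end{align*}
\begin{proof} Set $F(z,t) = f^t(z)$. For a smooth form $\alpha$, the $t$-derivatives of $\alpha(F_z)$ of order at most two are bounded by a multiple of $1 + \brs{u'}^2 + \brs{v'}^2$, so we may differentiate under the integrals. Since $F^* \theta$ is closed, $\Delta \theta(F_z) = \del_z \del_{\bar z} \theta(V)$. Applying Green's formulas on $\brs{z} < r$ and letting $r \uparrow 1$ gives
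\begin{align*}
\Delta T_{\theta}(f^t) = \bint \theta(V)\, d\sigma, \qquad \Delta A_{\theta}(f^t) = \re \bint z\, \del_z (\theta(V))\, d\sigma.
\end{align*}
As $\theta + \ddb \varphi_g = -\rho_C(g)$, the first two claims follow. For the third, we have $\Delta \brs{F_z}^2 = \brs{\N_t F_z}^2 - \Omega^h(V, \bar V, f', \bar{f'})$, and $\N_t F_z$ differs from $\N_z V$ by the torsion evaluated on $V$ and $f'$.
\end{proof}
\end{lemma}

\begin{lemma} \label{l:sections} Let $g$ be a Hermitian metric, let $0 < \eta \leq 1$, and suppose $f \in \DD$ satisfies $\eta A(f) + \eta^2 E(f) \leq \Lambda$. Then there are admissible sections $V_1, \dots, V_n$ and a function $0 \leq \beta \leq 1$ so that $g(V_j, \bar V_k) = \beta \delta_{jk}$ on $\del D$, and
\begin{align*}
\eta^2 \bint \brs{\N_z V_j}^2 d\sigma \leq C(g, \Lambda), \qquad \sum_j \brs{\N_z V_j(0)}^2 \geq c(\Lambda)\, e^{-\Theta_g(f)/n}.
\end{align*}
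The constant $c(\Lambda)$ does not depend on $g$.
\begin{proof} It suffices to treat smooth discs. Indeed, the sections for $f_r$, expressed in the chart (\ref{f:chart}), are bounded and have derivatives bounded in $\mathcal H^2$. A subsequence converges uniformly as $r \uparrow 1$, with derivatives converging weakly, and the conclusions pass to the limit.

So let $f$ be smooth, and put $d\mu = \brs{f'}^2 d\lambda$. By the factorization theorem for loops (\cite{PressleySegal} Theorem 8.1.1), $f^* T^{1,0} M$ has a holomorphic frame $e_1, \dots, e_n$, smooth on $\bar D$, which is $g$-orthonormal on $\del D$. The function $\log \brs{e_1 \wedge \dots \wedge e_n}^2$ has $\del_z \del_{\bar z}$ equal to $\theta(f')$ and boundary values $-\varphi_g(f)$. Its value at $0$ is therefore $-\Theta_g(f)$, and the Hadamard and arithmetic-geometric mean inequalities give
\begin{align} \label{f:det}
\sum_j \brs{e_j(0)}^2 \geq n\, e^{-\Theta_g(f)/n}.
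\end{align}

We first estimate the derivative of the frame on the boundary. For $w \in \bar D$ and $\zeta \in \del D$ set
\begin{align*}
G(w) = \int_D \log \brs{\frac{1 - \bar z w}{w - z}}^2 d\mu(z), \quad P(z,\zeta) = \frac{1 - \brs{z}^2}{\brs{\zeta - z}^2}, \quad B(\zeta) = \int_D P(z,\zeta)\, d\mu(z).
\end{align*}
Then $G_{w \bar w} = -\brs{f'}^2$, and $G$ vanishes on $\del D$ with inward normal derivative $2B$. If $s = \sum a_j e_j$ for a constant unit vector $a$, then $\del_z \del_{\bar z} \log \brs{s}_g^2 \geq -C(g) \brs{f'}^2$, so $\log \brs{s}_g^2 \leq C(g) G$ by the maximum principle. The same holds for the dual frame. Hence the matrix $(g(e_j, \bar e_k))$ lies between $e^{-C(g) G} I$ and $e^{C(g) G} I$. On $\del D$ its tangential derivative vanishes and its normal derivative is at most $C(g) B$. Since $\del_z g(e_j, \bar e_k) = g(\N^g_z e_j, \bar e_k)$, we obtain
\begin{align} \label{f:framederiv}
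\brs{\N_z e_j} \leq C(g) \left( B + \brs{f'} \right) \qquad \text{on } \del D.
\end{align}

Next we estimate $B$. The radial projection of $m_f$ to $\del D$ has no atoms, so there are $N \leq 1 + (A(f) + L(f))/\ve$ points $\zeta_i \in \del D$ whose radii cut $\bar D$ into sectors of $m_f$-measure at most $\ve$. Let $\varrho(\zeta) = \min_i \brs{\zeta - \zeta_i}$, and fix $\zeta$ with $\varrho = \varrho(\zeta) > 0$. The ball $B(\zeta, \varrho/2)$ meets none of these radii, so Lemma \ref{l:osc} gives $d(f(z), f(\zeta)) \leq \delta$ for $\brs{z - \zeta} < \varrho/4$. The function $\psi = \chi_{f(\zeta)} \circ f$ vanishes to second order at $\zeta$. Dividing the Poisson-Green formula for $\psi(w)$ by $1 - \brs{w}^2$ and letting $w \to \zeta$ radially, we find
\begin{align*}
\int_D P(z,\zeta)\, \psi_{z \bar z}\, d\lambda = \bint \frac{\psi(\xi)}{\brs{\xi - \zeta}^2}\, d\sigma(\xi) \leq C \bint \min \left\{ \brs{\xi - \zeta}^{-2}, \MM(\zeta)^2 \right\} d\sigma(\xi) \leq C \MM(\zeta),
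\end{align*}
where $\MM$ is the Hardy-Littlewood maximal function of $\brs{f'}$ on $\del D$. By (\ref{f:chi}), it follows that
\begin{align*}
B(\zeta) \leq C \MM(\zeta) + C \int_{\brs{z - \zeta} \geq \varrho/4} P(z,\zeta)\, d\mu(z).
\end{align*}
Let $P_{\eta}(z,\zeta) = P(z/(1+\eta), \zeta)$ and $B_{\eta} = \int_D P_{\eta}\, d\mu$. If $\brs{z - \zeta} \geq \eta$ then $P \leq 4 P_{\eta}$. If $\brs{z - \zeta} < \eta$ then $P \leq 2/\brs{z - \zeta}$ and $P_{\eta} \geq 1/(2\eta)$. Therefore
\begin{align} \label{f:Best}
B \leq C \MM + C \left( 1 + \eta/\varrho \right) B_{\eta}.
\end{align}

We remove the last term by multiplying the frame by a holomorphic function. For $\brs{w} < 1 + \eta$ define
\begin{align*}
F(w) = \int_D \frac{1 + \eta + \bar z w}{1 + \eta - \bar z w}\, d\mu(z), \qquad q(w) = e^{-\eta F(w)} \prod_{i=1}^N \frac{1 - \bar \zeta_i w}{1 + \eta - \bar \zeta_i w}.
\end{align*}
Then $\re F \geq 0$, $F(0) = A(f)$, and $\re F = B_{\eta}$ on $\del D$. Each factor of $q$ has modulus at most $1$ for $\brs{w} \leq 1 + \eta/2$. Consequently, on $\del D$,
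\begin{align*}
\brs{q'} \leq 2/\eta, \qquad \brs{q} \leq e^{-\eta B_{\eta}} \min\{1, \varrho/\eta\}.
\end{align*}
With (\ref{f:Best}), the second bound gives $\eta \brs{q} B \leq C(1 + \eta \MM)$. Also $q(0) = e^{-\eta A(f)} (1 + \eta)^{-N} \geq c(\Lambda)$, because $\eta A(f) \leq \Lambda$ and $\eta L(f) \leq \sqrt{\Lambda}$.

Set $V_j = z q e_j$ and $\beta = \brs{q}^2$. By (\ref{f:framederiv}) we have $\eta \brs{\N_z V_j} \leq C(g)(1 + \eta \MM)$ on $\del D$, and $\int \MM^2 d\sigma \leq C E(f)$ by the maximal theorem. This is the first estimate. The second follows from (\ref{f:det}), since $\N_z V_j(0) = q(0) e_j(0)$.
\end{proof}
\end{lemma}

\subsection{Extremal discs}

\begin{prop} \label{p:schwarz} Assume (\ref{f:iso}). There is a constant $C_1$ so that $\Theta_g(f) \geq -C_1$ for every $f \in \DD$ and every Hermitian metric $g$ with $\tr_g \rho_C(g) \geq -n$.
\begin{proof} For $\gamma, \eta \in (0,1]$, and $R > 0$ to be chosen below, define
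\begin{align*}
\Pi_{\eta} = \eta A_{\theta} + \eta^2 E, \qquad \Phi_{\eta}(f) = \min \left\{ R^{-2} \brs{f'(0)}^2, 1 \right\} - \Theta_g(f) - \gamma \Pi_{\eta}(f),
\end{align*}
and let $m(\eta) = \sup_{\DD} \Phi_{\eta}$. The center $f(0)$ is not prescribed. Constants below are independent of $g, \gamma, \eta$ unless indicated. By (\ref{f:iso}),
\begin{align} \label{f:penalty}
\min \left\{ \Pi_{\eta},\ \Pi_{\eta} - \Pi_{\eta/2} \right\} \geq c_0 \eta A + \tfrac{1}{2} \eta^2 E - C.
\end{align}
Together with (\ref{f:coercive}), this shows that $m(\eta)$ is finite and that $A$, $T$ and $E$ are bounded along a maximizing sequence of smooth discs. By Lemma \ref{l:compact}, $m(\eta)$ is attained.

Suppose now that either $\gamma = 1$, or $\Theta_g$ is bounded below on $\DD$. In the first case (\ref{f:coercive}) and (\ref{f:penalty}) give $m(\eta) \leq C(g) + C_2 \log(1/\eta)$, with $C_2$ independent of $g$ and $R$. In the second case $m$ is bounded above. In either case, there are arbitrarily small $\eta = 2^{-k}$ with
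\begin{align*}
m(\eta/2) - m(\eta) \leq \gamma (C_2 + 1).
\end{align*}
Fix such an $\eta$, and let $f$ maximize $\Phi_{\eta}$. Since $\gamma (\Pi_{\eta} - \Pi_{\eta/2})(f) = \Phi_{\eta/2}(f) - m(\eta)$, we conclude from (\ref{f:penalty}) that
\begin{align*}
\eta A(f) + \eta^2 E(f) \leq \Lambda,
\end{align*}
where $\Lambda$ is independent of $g, \gamma, \eta$ and $R$.

To bound $f'(0)$, we compare $f$ with the discs $f \circ \phi_p$, where $\phi_p(z) = (z + p)/(1 + \bar p z)$ and $\brs{p} = r \leq \frac{1}{2}$. One has $A_{\theta}(f \circ \phi_p) = A_{\theta}(f)$ and $E(f \circ \phi_p) \leq 3 E(f)$. The mean over $\brs{p} = r$ of $\log \brs{\phi_p^{-1}(z)}^{-2}$ is $\log \max\{\brs{z}, r\}^{-2}$, and the mean of the measures $(\phi_p)_* \sigma$ is $\sigma$. Hence the mean of $\Theta_g(f \circ \phi_p)$ is $\Theta_g(f) - T_{\theta}(f_r)$. Averaging the inequality $\Phi_{\eta}(f \circ \phi_p) \leq \Phi_{\eta}(f)$ thus gives
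\begin{align*}
T_{\theta}(f_r) \leq 1 + 2\Lambda \qquad \text{for all } r \leq \tfrac{1}{2}.
\end{align*}
By Lemma \ref{l:coercive}, $\brs{f'(0)} \leq R_0$, with $R_0$ independent of $g, \gamma, \eta$ and $R$. We now fix $R = R_0 + 1$, so that the first term of $\Phi_{\eta}$ equals $R^{-2} \brs{f'(0)}^2$ near the maximizer.

Vary $f$ along the sections $V_j$ of Lemma \ref{l:sections}. Each variation satisfies $\Delta \Phi_{\eta}(f^t) \leq 0$, and Lemma \ref{l:variation} gives $\Delta \Pi_{\eta}(f^t) \leq C(g)$. Summing over $j$, we obtain
\begin{align*}
c\, e^{-\Theta_g(f)/n} \leq R^{-2} \sum_j \brs{\N_z V_j(0)}^2 \leq - \bint \beta \tr_g \rho_C(g)\, d\sigma + \gamma C(g) \leq n + \gamma C(g).
\end{align*}
Since $\Pi_{\eta} \geq -C$, this implies $m(\eta) \leq C + n \log(n + \gamma C(g))$. For any fixed $\tilde f \in \DD$ we have $\Pi_{\eta}(\tilde f) \to 0$ as $\eta \to 0$, and therefore
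\begin{align*}
\Theta_g(\tilde f) \geq -C - n \log \left( n + \gamma C(g) \right).
\end{align*}
The case $\gamma = 1$ shows that $\Theta_g$ is bounded below. The estimate is then valid for every $\gamma$, and we let $\gamma \to 0$.
\end{proof}
\end{prop}

\subsection{Flat lines}

Any holomorphic curve satisfies
\begin{align} \label{f:bochner}
\del_z \del_{\bar z} \brs{f'}^2 = \brs{\N_z f'}^2 - H(f') \brs{f'}^4.
\end{align}
In particular, if $H \leq 0$ then $\log \brs{f'}$ and all positive powers of $\brs{f'}$ are subharmonic.

\begin{lemma} \label{l:flatdegree} Suppose $H \leq 0$, and let $f$ be a flat line. Then $T_{\theta}(f_r) \geq -C \log r$ for all $r \geq 2$.
\begin{proof} We have $A(f_r) = E(f_r) = r^2$, so Lemma \ref{l:sections} applies to $f_r$ with $g = h$, $\eta = r^{-2}$ and $\Lambda = 2$. By subharmonicity, $E(\tilde f) \geq |\tilde f'(0)|^2$ for all $\tilde f \in \DD$, with equality at $f_r$. Taking $\Delta$ of this inequality along $V_j$ and using Lemma \ref{l:variation} gives $\brs{\N_z V_j(0)}^2 \leq C r^4$. Hence $e^{-T_{\theta}(f_r)/n} \leq C r^4$.
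\end{proof}
\end{lemma}

\begin{lemma} \label{l:lamination} Suppose $H \leq 0$, and let $S$ be an Ahlfors current. Then there is a compact set $Z$ of unit vectors in $T^{1,0} M$, with a continuous action of $\C$ and an invariant probability measure $\nu$, so that $S(\theta) = \int_Z \theta(v)\, d\nu$ and every orbit has the form $z \mapsto f'(z)$ for a flat line $f$.
\begin{proof} Let $f = f_k$ be the smooth discs defining $S$, and write $A = A(f)$, $L = L(f)$ and $w = \brs{f'}$. Where $w > 0$, set $\xi = f'/w$ and $b = \brs{\N_z f'}/w$. Then $\brs{w_z} \leq wb/2$, and (\ref{f:bochner}) gives $w_{z \bar z} \geq w b^2/4$. Define
\begin{align*}
W = \{ (1 - \brs{z}^2) w \geq 1 \}, \qquad W' = \{ (1 - \brs{z}^2) w \leq 2 \}.
\end{align*}
Green's formula for the subharmonic function $w$ gives $\int_W b^2 d\lambda \leq 4L$. Since $\sqrt{w}$ is subharmonic, the radial maximal function $w^*$ satisfies $\int w^* d\sigma \leq CL$. Therefore
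\begin{align*}
\int_{W'} w^2 d\lambda \leq C \bint \int_0^1 \min \left\{ (w^*)^2, (1 - r)^{-2} \right\} dr\, d\sigma \leq CL.
\end{align*}
Let $\chi$ be a fixed cutoff function of $\log((1 - \brs{z}^2) w)$, supported in $W$ and equal to $1$ outside $W'$. Then $\brs{d\chi} \leq C (b + w 1_{W'})$, and so
\begin{align} \label{f:errors}
\int_W (b + \brs{d\chi})(b + w)\, d\lambda \leq C (L + \sqrt{AL}) = o(A).
\end{align}
A subsequence of the measures $A^{-1} \xi_* (\chi w^2 d\lambda)$ converges to a probability measure $\nu$ on the unit sphere bundle, and $S(\theta) = \int \theta(v) d\nu$. Let $Z$ be its support.

Let $X, Y$ be the vector fields on the sphere bundle whose values at $v$ are the horizontal lifts of $v + \bar v$ and $J(v + \bar v)$. Then $\del_x \xi = wX + O(b)$ and $\del_y \xi = wY + O(b)$. For a smooth function $\psi$ on the sphere bundle, integration by parts and (\ref{f:errors}) give
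\begin{align*}
\int \chi w^2 (X\psi)(\xi)\, d\lambda = \int \chi w\, \del_x (\psi(\xi))\, d\lambda + o(A) = o(A),
\end{align*}
and likewise for $Y$. Thus $\nu$ and $Z$ are invariant under both flows.

The Chern torsion has no $(1,1)$ part, so $[X,Y]$ is vertical, and is a constant multiple of the curvature vector $Q(v) = \Omega^h(v, \bar v) v$. We have $\N_{\bar z} \N_z f' = -w^3 Q(\xi)$ and $\N_z (Q(\xi)) = O(b + w)$. Integrating by parts and using (\ref{f:errors}) again,
\begin{align*}
\int \chi w^2 \brs{Q(\xi)}^2 d\lambda = \int \left< \N_z f', \N_z \left( \chi w^{-1} Q(\xi) \right) \right> d\lambda = o(A).
\end{align*}
Hence $[X,Y]$ vanishes on $Z$. As $Z$ is invariant under both flows, they commute on $Z$ and define an action of $\C$. By the definition of $X$ and $Y$, an orbit projects to a holomorphic map $\C \to M$ whose derivative is the orbit itself.
\end{proof}
\end{lemma}

\subsection{Proofs}

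\begin{proof}[Proof of Theorem \ref{t:criterion}] An ample bundle has positive degree on every nonzero closed positive current. Conversely, suppose $K_M \cdot S > 0$ for all Ahlfors currents, so that (\ref{f:iso}) holds.

We first show that $K_M$ is nef. Proposition \ref{p:schwarz}, applied to a large constant multiple of $h$, shows that $T_{\theta}$ is bounded below. Hence
\begin{align*}
\psi(x) = \inf \{ T_{\theta}(f) : f \text{ a smooth disc with } f(0) = x \}
\end{align*}
is a bounded function. Rosay's theorem \cite{Rosay} states that on any complex manifold, the infimum of the boundary means of a continuous function over discs with a given center is plurisubharmonic in the center, provided it is finite. Apply this to $\log \brs{s}^2$ on the complement of the zero section in $K_M^{-1}$. Every smooth disc in $M$ lifts with any prescribed center, and by Green's formula the infimum is $\log \brs{s}^2 + \psi$. Thus $\theta + \ddb \psi \geq 0$. A closed positive current with zero Lelong numbers has nef class (\cite{DemaillyReg} Corollary 6.4), so for each $t > 0$ there is a smooth function $\psi_t$ with $\theta + t\omega + \ddb \psi_t > 0$.

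Next we show that $K_M$ is big. By Cherrier's theorem \cite{Cherrier}, for $0 < t \leq 1$ there is then a smooth solution of
\begin{align*}
\omega_t = \theta + t\omega + \ddb \varphi_t > 0, \qquad \omega_t^n = e^{\varphi_t} \omega^n.
\end{align*}
The maximum principle gives $\varphi_t \leq C$. Since $\rho_C(\omega_t) = t\omega - \omega_t \geq -\omega_t$, Proposition \ref{p:schwarz} applied to constant discs gives $\varphi_t \geq -C_1$. Locally, $\omega_t$ is therefore dominated by $\ddb$ of a uniformly bounded plurisubharmonic function, and the Chern-Levine-Nirenberg inequality \cite{CLN} yields $\int_M \omega_t^{n-1} \wedge \omega \leq C$. The form $\alpha_t = \omega_t - t\omega$ is the curvature of a smooth metric on $K_M$. Let $U_t$ be the set where it is nondegenerate with at most one negative eigenvalue. If $\mu_i > 0$ are the eigenvalues of $t\omega$ with respect to $\omega_t$, then $\prod (1 - \mu_i) \geq 1 - \sum \mu_i$ on $U_t$, and $1 - \sum \mu_i \leq 0$ elsewhere. So for small $t$,
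\begin{align*}
\int_{U_t} \alpha_t^n \geq \int_M \omega_t^n - nt \int_M \omega_t^{n-1} \wedge \omega \geq e^{-C_1} \int_M \omega^n - Ct > 0.
\end{align*}
By Demailly's holomorphic Morse inequalities \cite{DemaillyMorse}, this positivity implies that $K_M$ is big and $M$ is Moishezon.

Finally, let $\pi : \tilde M \to M$ be a modification with $\tilde M$ smooth and projective. The section ring of $\pi^* K_M$ is the canonical ring of $\tilde M$, which is finitely generated \cite{BCHM}. A nef and big line bundle with finitely generated section ring is semiample (\cite{Lazarsfeld} Theorem 2.3.15). Hence a multiple of $K_M$ defines a holomorphic map $\kappa$ from $M$ onto the canonical model, which has canonical singularities. The fibers of the birational morphism $\kappa \circ \pi$ are rationally chain connected (\cite{HaconMcKernan} Corollary 1.5). A positive-dimensional fiber of $\kappa$ would thus contain a rational curve, on which $K_M$ has degree zero. Exhausting this curve by discs would produce an Ahlfors current of degree zero. So $\kappa$ is finite, and $K_M$ is ample.
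\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mainthm}] If a flat line satisfies $r^{-2} A_{\theta}(f_r) \to \ell$, then $r^{-2} T_{\theta}(f_r) \to \ell$ as well. When $K_M$ is ample, $\theta + \ddb \psi \geq c\omega$ for some smooth $\psi$, so $T_{\theta}(f_r) \geq c r^2 - C$. Thus (1) and (2) cannot both hold.

If $K_M$ is not ample, Theorem \ref{t:criterion} provides an Ahlfors current with $S(\theta) \leq 0$. Apply Wiener's ergodic theorem \cite{Wiener} to the action in Lemma \ref{l:lamination}. For $\nu$-almost every $v$, the flat line with $f'(0) = v$ has a limit $\ell(v) = \lim r^{-2} A_{\theta}(f_r)$, and $\int \ell\, d\nu = S(\theta) \leq 0$. Lemma \ref{l:flatdegree} shows that $\ell \geq 0$. Hence $\ell = 0$ almost everywhere, and (1) holds.

Lastly, assume (\ref{f:curvop}). Take $\xi = \zeta v \otimes \bar w + \bar \zeta w \otimes \bar v$ and average over $\brs{\zeta} = 1$. This gives $\re \Omega^h(w, \bar v, v, \bar w) \leq 0$ for all $v, w$, so the contraction $h^{\bar l k} \Omega^h_{k \bar j i \bar l}$ has nonpositive real part. In terms of the Chern connection coefficients, this contraction is (cf.\ \cite{LiuYang})
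\begin{align*}
- \del_{\bar j} \Gamma_{ki}^k = \rho_C(h)_{i \bar j} + \del_{\bar j} \tau_i, \qquad \tau_i = \Gamma_{ik}^k - \Gamma_{ki}^k.
\end{align*}
Here $\tau$ is a global $(1,0)$-form, so $\int_C \bar \del \tau = 0$ for every curve $C$. Therefore $\int_C \rho_C(h) \leq 0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ample}] In case (1), the tangent vectors of a flat line form a connected subset of the compact set of unit vectors on which $H = 0$. So $\theta(f')$ has a fixed sign and is bounded away from zero, and Theorem \ref{t:mainthm} applies. In case (3), $K_M \cdot S$ is the value of $S$ on the $(1,1)$ part of the taming form, which is positive, and Theorem \ref{t:criterion} applies.

For case (2), we claim that the discs defining any Ahlfors current $S$ satisfy
\begin{align} \label{f:taut}
\liminf_{k \to \infty} \frac{1}{A(f_k)} \int_D H(f_k') \brs{f_k'}^2 d\lambda \geq 0.
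\end{align}
Given this, the hypothesis yields $a S(\theta) > 0$, so Theorem \ref{t:criterion} applies again.

We use the Fiala-Hartman inequality \cite{Fiala, Hartman}. For a smooth metric on $\bar D$ with Gauss curvature $K$, area $a_0$ and boundary length $\ell_0$, let $D_t$ be the set of points at distance greater than $t$ from $\del D$. Then the area of $D \setminus D_t$ is $\int_0^t \ell(s)\, ds$, where for almost every $t$
\begin{align*}
0 \leq \ell(t) \leq \ell_0 + \int_0^t \left( \int_{D_s} K \right) ds.
\end{align*}
For $f = f_k$ and $\epsilon > 0$, take the metric $(\brs{f'}^2 + \epsilon) \brs{dz}^2$. By (\ref{f:bochner}), its curvature is at most $\hat K = 2 H(f') \brs{f'}^4 (\brs{f'}^2 + \epsilon)^{-2}$, and $|\hat K| \leq C$. It follows first that $\ell(t) \leq \ell_0 + C t a_0$, so that $D \setminus D_s$ has area at most $s \ell_0 + C s^2 a_0$. Using the inequality once more, we get
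\begin{align*}
\int_D \hat K \geq - \ell_0/t - C (t \ell_0 + t^2 a_0).
\end{align*}
Let $\epsilon \to 0$, divide by $A(f_k)$, let $k \to \infty$, and then let $t \to 0$. This proves (\ref{f:taut}).
\end{proof}

\end{document}
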